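\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\R{\mathbb R}
\def\Cy{\mathcal C}
\def\al{\alpha}
\def\be{\beta}
\def\ka{\kappa}
\def\De{\Delta}
\def\na{\nabla}
\def\pa{\partial}
\def\Om{\Omega}
\def\vep{\varepsilon}

\title[Stable solutions of the Lane--Emden system]{The Joseph--Lundgren threshold for stable solutions of the Lane--Emden system and related boundary value problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J47, 35B53, 35B35, 35B45, 26D10}
\keywords{Lane--Emden system; stable solution; Joseph--Lundgren curve; Hardy--Rellich inequality; extremal solution}

\begin{document}

\begin{abstract}
W. Chen, L. Dupaigne, and M. Ghergu found the curve in the $(p,q)$-plane which decides whether the Lane--Emden system
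\[
-\De u=|v|^{p-1}v,\qquad -\De v=|u|^{q-1}u\qquad\text{in }\R^n
\]
has a stable positive \emph{radial} solution. We prove that the same curve is the threshold without any symmetry assumption, in every dimension. The result covers positive solutions for all $p,q>0$ with $pq>1$, and sign-changing solutions if moreover $p,q\geq1$. We also treat solutions which are stable only outside a compact set, and we obtain universal pointwise bounds. As an application, for $p,q>1$ below the curve, the extremal solutions of the associated Dirichlet problem are bounded in every smooth bounded domain. The proof lowers the stability condition, a weighted Rellich inequality, to an inequality of first order. No monotonicity formula is used.
\end{abstract}

\maketitle

\section{Introduction}

Liouville theorems for stable solutions are a main source of a priori estimates for supercritical elliptic problems. The model case is the equation $-\De u=|u|^{p-1}u$ in $\R^n$. Farina \cite{Far} proved that it has a nontrivial stable solution exactly when $n\geq11$ and $p$ is at least the exponent of Joseph and Lundgren \cite{JL}. The corresponding theorem for $\De^2u=|u|^{p-1}u$ is due to D\'avila, Dupaigne, Wang, and Wei \cite{DDWW}, and it rests on a monotonicity formula. Both equations are special cases of the Lane--Emden system
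\begin{equation}\label{LE}
\left\{
\begin{aligned}
-\De u&=|v|^{p-1}v,\\
-\De v&=|u|^{q-1}u,
\end{aligned}
\right.
\end{equation}
which is the subject of this paper.

We first fix our notation. Throughout, $n\geq2$, $p,q>0$, and $pq>1$. A solution is a pair of $C^2$ functions. \emph{If $\min\{p,q\}<1$, we require in addition that $u$ and $v$ be positive.} We put
\[
\al=\frac{2(p+1)}{pq-1},\qquad \be=\frac{2(q+1)}{pq-1},\qquad \ka=\frac{n-2-\al-\be}2,
\]
so that $p\be=\al+2$ and $q\al=\be+2$. The system is invariant under the scaling
\begin{equation}\label{scaling}
(u,v)\mapsto\big(R^\al u(R\,\cdot),R^\be v(R\,\cdot)\big).
\end{equation}
The equation $\ka=0$ describes the critical Sobolev hyperbola, and $\ka>0$ is the supercritical range. Following Montenegro \cite{Mon}, a solution is called \emph{stable} in an open set $\Om$ if there are positive functions $\xi,\zeta\in C^2(\Om)$ such that
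\begin{equation}\label{stable}
-\De\xi\geq p|v|^{p-1}\zeta,\qquad -\De\zeta\geq q|u|^{q-1}\xi\qquad\text{in }\Om.
\end{equation}

For $p,q\geq1$, Chen, Dupaigne, and Ghergu \cite{CDG} showed that a stable positive radial solution in $\R^n$ exists if and only if
\begin{equation}\label{JL}\tag{JL}
\ka>0\quad\text{and}\quad pq\,\al\be\,(n-2-\al)(n-2-\be)\leq\Big(\frac{(n-2)^2-(\al-\be)^2}4\Big)^2 .
\end{equation}
Equality in the second condition defines the Joseph--Lundgren curve. This raised the question of whether \eqref{JL} is also necessary for nonradial solutions. Cowan \cite{Cow1} excluded stable positive solutions under an explicit condition, which holds for $n\leq10$ and $p,q>2$. The range was enlarged by Hajlaoui, Harrabi, and Mtiri \cite{HHM} and by Mtiri and Ye \cite{MY}. Further results, for $n\leq10$ and for homogeneous solutions, are due to Dupaigne, Ghergu, and Hajlaoui \cite{DGH}. To our knowledge, for $n\geq11$ the curve has been reached only when the system reduces to a single equation, that is, when $p=q$ or $\min\{p,q\}=1$.

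Our first result settles the question.

\begin{theorem}\label{Main}
The system \eqref{LE} has a nontrivial stable solution in $\R^n$ if and only if \eqref{JL} holds. When \eqref{JL} holds, there is one which is positive, bounded, and radial.
\end{theorem}

The main content is the nonexistence statement. The existence statement is that of \cite{CDG} when $p,q\geq1$, and we give a short proof which works for all exponents. Condition \eqref{JL} forces $\ka>4$, see \eqref{g-1} below, so it never holds for $n\leq10$. A rescaling argument turns Theorem \ref{Main} into a local estimate.

\begin{corollary}\label{Universal}
Suppose that \eqref{JL} fails. Then there is $C=C(n,p,q)$ such that every solution which is stable in an open set $\Om\neq\R^n$ satisfies
\[
|u(x)|^{1/\al}+|v(x)|^{1/\be}\leq\frac C{\operatorname{dist}(x,\pa\Om)}\qquad\text{for all }x\in\Om .
\]
\end{corollary}

Next, we assume stability only near infinity.

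\begin{theorem}\label{Outside}
Suppose that \eqref{JL} fails, and let $(u,v)$ be a solution of \eqref{LE} in $\R^n$ which is stable outside a compact set. Then $u\in L^{q+1}(\R^n)$ and $v\in L^{p+1}(\R^n)$. If $\ka\neq0$, then $u\equiv v\equiv0$.
\end{theorem}

The case $\ka=0$ is a true exception, as the Aubin--Talenti functions show for $p=q$. For positive solutions and $\ka<0$, Theorem \ref{Outside} was proved in \cite{MY}. That range belongs to the Lane--Emden conjecture, on which we refer to \cite{Le} for recent work. Our contribution concerns the supercritical range.

Finally, let $\Om$ be a smooth bounded domain and consider
\begin{equation}\label{Dir}
\left\{
\begin{aligned}
-\De u&=\lambda(1+v)^p&&\text{in }\Om,\\
-\De v&=\mu(1+u)^q&&\text{in }\Om,\\
u&=v=0&&\text{on }\pa\Om.
\end{aligned}
\right.
\end{equation}
Let $p,q>1$. By \cite{Mon}, every ray from the origin in the open quadrant $\lambda,\mu>0$ contains an extremal point $(\lambda^*,\mu^*)$ with the following property. Before this point, \eqref{Dir} has a minimal positive classical solution, which is stable, and beyond it there is no positive classical solution. The minimal solutions increase along the ray, and their limit at $(\lambda^*,\mu^*)$ is called the \emph{extremal solution}. Its boundedness was studied by Cowan \cite{Cow2} in a smaller range of exponents than the following one.

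\begin{theorem}\label{Extremal}
Let $p,q>1$ and suppose that \eqref{JL} fails. Then, for every smooth bounded domain $\Om$, all extremal solutions of \eqref{Dir} are bounded, and hence smooth.
\end{theorem}

Let us describe the method and a related one. Ng\^o and Nguyen \cite{NN} prove a supercritical Sobolev inequality of higher order by lowering its order. A Hardy--Rellich inequality replaces the higher order norm of a radial function by a first order integral with a power weight, and a change of the radial variable then absorbs the weight. Our argument also lowers the order of an inequality. For positive solutions, stability gives the weighted Rellich inequality
\[
\int q u^{q-1}\phi^2\,dx\leq\int\frac{(\De\phi)^2}{p v^{p-1}}\,dx
\]
for compactly supported $\phi$. In Lemma \ref{FirstOrder} we lower it to a first order inequality in the variable $t=\ln|x|$. To do so without radial symmetry, we factor the Laplacian through the generators of dilations and rotations, all of which commute with a weighted Green operator. When the resulting inequality is applied to the two nonlinearities, its gradient terms cancel exactly against those given by the equations, and what remains is \eqref{JL}.

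The usual first order consequence of stability \cite{CG,Cow1} involves the geometric mean of the two potentials. Ours keeps them apart, and this retains the term $(\al-\be)^2$ in \eqref{JL}. Testing stability with weighted derivatives of the solution is a classical idea; see \cite{CC,CFRS} for scalar equations.

The plan of the paper is the following.

\tableofcontents

\section{Preliminaries}

We write $v^p$ for $|v|^{p-1}v$ and $u^q$ for $|u|^{q-1}u$, and we set
\[
W_1=p|v|^{p-1},\qquad W_2=q|u|^{q-1},\qquad Q=|v|^{p+1}+|u|^{q+1},\qquad M=\max\{|u|^{1/\al},|v|^{1/\be}\}.
\]
By our convention on solutions, $W_1$ and $W_2$ are continuous, and $v^p$ and $u^q$ are of class $C^1$. Unless otherwise stated, constants depend only on $n$, $p$, and $q$.

\subsection{Inequalities implied by stability}

Let $G_D$ denote the Dirichlet Green function of $-\De$ in $D$, and also the corresponding integral operator. The first lemma is the Birman--Schwinger form of stability, and its proof is Schur's test.

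\begin{lemma}\label{Schur}
Let $(u,v)$ be stable in $\Om$. Then, for every smooth bounded domain $D\Subset\Om$ and all $f_1,f_2\in L^\infty(D)$,
\begin{equation}\label{BS}
2\int_D W_1f_1\,G_D[W_2f_2]\,dx\leq\int_D W_1f_1^2\,dx+\int_D W_2f_2^2\,dx .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{stable} and the maximum principle, $G_D[W_1\zeta]\leq\xi$ and $G_D[W_2\xi]\leq\zeta$ in $D$. It suffices to multiply
\[
2f_1(x)f_2(y)\leq f_1(x)^2\,\frac{\xi(y)}{\zeta(x)}+f_2(y)^2\,\frac{\zeta(x)}{\xi(y)}
\]
by $G_D(x,y)W_1(x)W_2(y)$ and to integrate over $D\times D$.
\end{proof}

Only \eqref{BS} enters the nonexistence results and the estimates. Therefore, \emph{except in Subsection \ref{SubExist}, we call a solution stable in $\Om$ whenever it satisfies the conclusion of Lemma \ref{Schur}}. This notion is invariant under translations and under \eqref{scaling}.

We now pass to the cylinder $\Cy=\R\times\mathbb S^{n-1}$ with the measure $dt\,d\theta$, writing $x=r\theta$ and $r=e^t$. For $\gamma\in\R$ we have
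\[
-\De(r^{-\gamma}\Phi)=r^{-\gamma-2}L_\gamma\Phi,\qquad
L_\gamma=-\pa_t^2-\De_\theta-(n-2-2\gamma)\pa_t+c_\gamma,
\]
where $c_\gamma=\gamma(n-2-\gamma)$. Hence $U=r^\al u$ and $V=r^\be v$ solve
\begin{equation}\label{LEcyl}
L_\al U=V^p,\qquad L_\be V=U^q .
\end{equation}
Put $P_1=p|V|^{p-1}$ and $P_2=q|U|^{q-1}$.

In the rest of this subsection we assume $\ka\geq0$, which implies $n\geq3$. Let
\[
a=\ka+\al,\qquad b=\ka+\be .
\]
Then
\[
a+b=n-2,\qquad c_a=c_b=ab=\frac{(n-2)^2-(\al-\be)^2}4 .
\]
The rotation fields $R_{jk}=x_j\pa_k-x_k\pa_j$ are skew-adjoint on $\Cy$ and satisfy
\[
\sum_{j<k}R_{jk}^2=\De_\theta,\qquad\sum_{j<k}(R_{jk}F)^2=|\na_\theta F|^2.
\]
Given numbers
\begin{equation}\label{mtau}
m_1,m_2>0,\quad\tau\in[0,1]\qquad\text{with}\qquad m_1m_2=ab,\quad\tau(m_1-m_2)=a-b,
\end{equation}
we define two vector-valued operators of first order by
\[
D_iF=\Big((R_{jk}F)_{j<k},\ \pa_tF-\tau m_iF,\ \sqrt{1-\tau^2}\,m_iF\Big),\qquad i=1,2 .
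\]
The conditions \eqref{mtau} give the factorization
\begin{equation}\label{factor}
D_1^*D_2=-\De_\theta-\pa_t^2-\tau(m_1-m_2)\pa_t+m_1m_2=L_b .
\end{equation}

The following lemma is the key step.

\begin{lemma}[Reduction to first order]\label{FirstOrder}
Let $\ka\geq0$, assume \eqref{mtau}, and let $(u,v)$ be stable in $\R^n\setminus\{0\}$. Let $F_1,F_2\in C^1_c(\Cy)$ satisfy $D_iF_i=P_i\Phi_i$ for some bounded, compactly supported, vector-valued functions $\Phi_i$. Then
\begin{equation}\label{eqFirst}
2\int_\Cy F_1F_2\leq\int_\Cy P_1|\Phi_1|^2+\int_\Cy P_2|\Phi_2|^2 .
\end{equation}
\end{lemma}

For a positive solution, the right hand side is $\int_\Cy|D_1F_1|^2/P_1+\int_\Cy|D_2F_2|^2/P_2$, and $F_1,F_2$ are arbitrary.

\begin{proof}
Let $D$ run through annuli exhausting $\R^n\setminus\{0\}$. Since $n\geq3$, the functions $G_D$ increase to the Newtonian kernel $G$. Thus \eqref{BS} holds with $G$ in place of $G_D$, for bounded $f_1,f_2$ with compact support in $\R^n\setminus\{0\}$. For functions on $\Cy$ define
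\[
\mathcal GH=r^b\,G[r^{-b-2}H].
\]
This operator has a locally integrable kernel. It commutes with rotations and, by the homogeneity of $G$, with translations in $t$. Moreover, $\mathcal GL_bF=F$ for $F\in C_c^\infty(\Cy)$.

Let $\phi_1,\phi_2$ be bounded scalar functions with compact support in $\Cy$, and take $f_1=r^{-b}\phi_1$ and $f_2=r^{-a}\phi_2$. Since $W_1=r^{b-a-2}P_1$ and $W_2=r^{a-b-2}P_2$, we have
\[
W_1f_1=r^{-a-2}P_1\phi_1,\qquad W_2f_2=r^{-b-2}P_2\phi_2 .
\]
As $dx=r^{a+b+2}\,dt\,d\theta$, all powers of $r$ cancel in \eqref{BS}, which becomes
\begin{equation}\label{BScyl}
2\int_\Cy P_1\phi_1\,\mathcal G[P_2\phi_2]\leq\int_\Cy P_1\phi_1^2+\int_\Cy P_2\phi_2^2 .
\end{equation}

On the other hand, $\mathcal G$ commutes with each component of $D_1^*$. Hence \eqref{factor} gives
\begin{equation}\label{identity}
\int_\Cy D_1F_1\cdot\mathcal G[D_2F_2]=\int_\Cy F_1\,\mathcal G[L_bF_2]=\int_\Cy F_1F_2
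\end{equation}
for $F_1,F_2\in C_c^\infty(\Cy)$. The two outer terms are equal for $F_1,F_2\in C_c^1(\Cy)$ as well, by approximation. We apply \eqref{BScyl} to each pair of corresponding components of $\Phi_1$ and $\Phi_2$ and add. By \eqref{identity}, the result is \eqref{eqFirst}.
\end{proof}

The freedom in \eqref{mtau} is exactly what is needed to reach the curve.

\begin{lemma}\label{Constants}
Let $\ka\geq0$ and $p\geq q$, and suppose that \eqref{JL} fails. Then there are $m_1,m_2,\tau$ satisfying \eqref{mtau} and
\begin{equation}\label{gap}
m_1^2<p\,c_\be,\qquad m_2^2<q\,c_\al .
\end{equation}
\end{lemma}

\begin{proof}
For $s>0$ let $g(s)=(s+2)(s+2\ka)/(s+\ka)^2$, so that
\begin{equation}\label{g-1}
g(s)-1=\frac{2s+4\ka-\ka^2}{(s+\ka)^2}.
\end{equation}
Since $p\be=\al+2$ and $n-2-\be=\al+2\ka$, we have $p\,c_\be=a^2g(\al)$. Likewise $q\,c_\al=b^2g(\be)$. Thus the second condition in \eqref{JL} reads $g(\al)g(\be)\leq1$. By \eqref{g-1} it is violated whenever $0\leq\ka\leq4$. Under our hypotheses we therefore have
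\[
g(\al)g(\be)>1 .
\]
The assumption $p\geq q$ gives $\al\geq\be$. If $g(\al)\leq1$, then \eqref{g-1} would give $g(\be)\leq1$ too, which is impossible. Hence $g(\al)>1$, and we can choose $\sigma>1$ with
\[
\frac1{g(\be)}<\sigma^2<g(\al).
\]
Then $m_1=\sigma a$ and $m_2=b/\sigma$ satisfy \eqref{gap} and $m_1m_2=ab$. Finally, $m_1-m_2>a-b\geq0$, so $\tau=(a-b)/(m_1-m_2)$ lies in $[0,1)$.
\end{proof}

\subsection{Estimates for stable solutions}

The next two lemmas hold for every value of $\ka$.

\begin{lemma}\label{Energy}
If $(u,v)$ is stable in $B_{4R}(x_0)$, then
\[
\int_{B_R(x_0)}Q\,dx\leq CR^{2\ka}.
\]
\end{lemma}

\begin{proof}
By scaling we may assume $x_0=0$ and $R=1$. Write $G=G_{B_3}$ and $E(s)=\int_{B_s}Q\,dx$. Fix $1\leq s<s'\leq2$ and put $d=s'-s$. Choose cut-off functions $\chi_1,\chi_2$ with values in $[0,1]$, whose derivatives of order $j\leq2$ are $O(d^{-j})$, such that
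\[
\chi_1\in C_c^\infty(B_{s+d/3}),\quad\chi_1=1\text{ on }B_s,\qquad
\chi_2\in C_c^\infty(B_{s'}),\quad\chi_2=1\text{ on }B_{s+2d/3}.
\]
Since $u^q=-\De v$, Green's formula gives $G[\chi_2u^q]=v+w$ in $B_{s+d/3}$, where
\[
w(x)=-\int v(y)\big(2\na_yG(x,y)\cdot\na\chi_2(y)+G(x,y)\De\chi_2(y)\big)\,dy .
\]
In this integral $|x-y|\geq d/3$. Therefore $|\De(\chi_1w)|\leq Cd^{-N}\|v\|_{L^1(B_{s'})}$ for some $N=N(n)$. Using $v^p=-\De u$, we find
\begin{align*}
\int\chi_1v^p\,G[\chi_2u^q]\,dx&=\int\chi_1|v|^{p+1}dx-\int u\,\De(\chi_1w)\,dx\\
&\geq\int_{B_s}|v|^{p+1}dx-Cd^{-N}E(s')^\nu,
\end{align*}
where
\[
\nu=\frac1{p+1}+\frac1{q+1}<1 .
\]
Now apply \eqref{BS} with $f_1=(p/q)^{1/4}\chi_1v/p$ and $f_2=(q/p)^{1/4}\chi_2u/q$. This gives
\[
2\int\chi_1v^p\,G[\chi_2u^q]\,dx\leq(pq)^{-1/2}E(s').
\]
The same estimates hold with the roles of $u$ and $v$ exchanged. Adding them and using Young's inequality, we obtain
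\[
E(s)\leq(pq)^{-1/2}E(s')+Cd^{-N}E(s')^\nu\leq\vartheta E(s')+Cd^{-N'}
\]
with $\vartheta<1$ and $N'=N/(1-\nu)$. Choose $\varrho\in(0,1)$ with $\varrho^{N'}>\vartheta$ and iterate along the radii $s_j=2-\varrho^j$. Then
\[
E(1)\leq\vartheta^jE(2)+C\sum_{i<j}(\vartheta\varrho^{-N'})^i .
\]
Since $E(2)$ is finite, the lemma follows as $j\to\infty$.
\end{proof}

\begin{lemma}\label{Limit}
Let $\Om$ be a connected open set, and let $(u_k,v_k)$ be stable solutions in open sets $\Om_k$. Suppose that every compact subset of $\Om$ is contained in $\Om_k$ for large $k$, and that the sequence is eventually bounded on it. Then a subsequence converges in $C^1_{\rm loc}(\Om)$, and the limit is either $(0,0)$ or a stable solution in $\Om$.
\end{lemma}

\begin{proof}
By elliptic estimates, a subsequence converges to a pair of $C^2$ functions satisfying \eqref{LE}. If $\min\{p,q\}<1$, both components of the limit are nonnegative and superharmonic. If one of them vanishes at a point, then it vanishes identically, and so does the other by \eqref{LE}. Thus a nontrivial limit is positive in this case. In all cases, if the limit is nontrivial, then $W_1$ and $W_2$ converge locally uniformly and \eqref{BS} passes to the limit.
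\end{proof}

\section{The Liouville type theorems}

\subsection{Nonexistence when \eqref{JL} fails: Proof of Theorem \ref{Main}, first part}

For $\ka\geq0$ we prove a stronger statement, which allows a singularity at the origin.

\begin{lemma}\label{Punctured}
Let $\ka\geq0$ and suppose that \eqref{JL} fails. Then \eqref{LE} has no nontrivial stable solution in $\R^n\setminus\{0\}$.
\end{lemma}

\begin{proof}
By symmetry we may assume $p\geq q$. Take $m_1,m_2,\tau$ from Lemma \ref{Constants}. Let $\chi=\chi(t)\in C_c^\infty(\R)$ with $0\leq\chi\leq1$, and put
\[
I_1=\int_\Cy\chi^2|V|^{p+1},\qquad I_2=\int_\Cy\chi^2|U|^{q+1},\qquad
J_1=\int_\Cy\chi^2P_1|\na V|^2,\qquad J_2=\int_\Cy\chi^2P_2|\na U|^2,
\]
where $\na=(\pa_t,\na_\theta)$. The errors caused by $\chi$ will be bounded by
\[
\mathcal E=\int_\Cy\big(|\chi'|+|\chi'|^2+|\chi''|\big)\big(|V|^{p+1}+|U|^{q+1}\big).
\]
We estimate the integral of the product of $F_1=\chi V^p$ and $F_2=\chi U^q$ in two ways.

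\smallskip
\noindent\textbf{Step 1}. We use the equations. By \eqref{LEcyl} and an integration by parts,
\[
\int_\Cy F_1F_2=\int_\Cy\chi^2V^pL_\be V
=J_1+c_\be I_1+\frac1{p+1}\int_\Cy\big[(\chi^2)'-(n-2-2\be)\chi^2\big]\pa_t|V|^{p+1}.
\]
After one more integration by parts in $t$, the last term is $O(\mathcal E)$. In the same way,
\[
\int_\Cy F_1F_2=\int_\Cy\chi^2U^qL_\al U=J_2+c_\al I_2+O(\mathcal E).
\]
Therefore
\begin{equation}\label{step1}
2\int_\Cy F_1F_2=J_1+J_2+c_\be I_1+c_\al I_2+O(\mathcal E).
\end{equation}

\smallskip
\noindent\textbf{Step 2}. We use stability. Since $\na(V^p)=P_1\na V$ and $V^p=P_1V/p$, we have $D_1F_1=P_1\Phi_1$ with
\[
\Phi_1=\Big((\chi R_{jk}V)_{j<k},\ \chi\,\pa_tV+\frac{\chi'-\tau m_1\chi}p\,V,\ \frac{\sqrt{1-\tau^2}\,m_1}p\,\chi V\Big).
\]
Expanding the square gives
\begin{align*}
P_1|\Phi_1|^2={}&\chi^2P_1|\na V|^2+\frac2{p+1}\,\chi(\chi'-\tau m_1\chi)\,\pa_t|V|^{p+1}\\
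&+\frac1p\big[m_1^2\chi^2-2\tau m_1\chi\chi'+(\chi')^2\big]|V|^{p+1}.
\end{align*}
We integrate the second term by parts in $t$ and obtain
\[
\int_\Cy P_1|\Phi_1|^2=J_1+\frac{m_1^2}p\,I_1+O(\mathcal E).
\]
The same computation applies to $F_2$. Hence Lemma \ref{FirstOrder} yields
\begin{equation}\label{step2}
2\int_\Cy F_1F_2\leq J_1+J_2+\frac{m_1^2}p\,I_1+\frac{m_2^2}q\,I_2+C\mathcal E .
\end{equation}

\smallskip
\noindent\textbf{Step 3}. When \eqref{step1} is inserted into \eqref{step2}, the terms $J_1$ and $J_2$ cancel, and
\begin{equation}\label{step3}
\Big(c_\be-\frac{m_1^2}p\Big)I_1+\Big(c_\al-\frac{m_2^2}q\Big)I_2\leq C\mathcal E .
\end{equation}
Both coefficients are positive by \eqref{gap}. For $T\in\R$ set
\[
S(T)=\int_{[T,T+1]\times\mathbb S^{n-1}}\big(|V|^{p+1}+|U|^{q+1}\big)=\int_{e^T<|x|<e^{T+1}}|x|^{-2\ka}Q\,dx .
\]
The annulus can be covered by a fixed number of balls $B_{|x|/8}(x)$ centered in it. Thus Lemma \ref{Energy} gives $S(T)\leq C$ for all $T$.

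For an integer $k\geq1$, choose $\chi$ equal to $1$ on $[-k,k]$ and supported in $[-k-1,k+1]$, with first and second derivatives bounded independently of $k$. Then \eqref{step3} gives
\[
\sum_{j=-k}^{k-1}S(j)\leq C\big(S(-k-1)+S(k)\big).
\]
The right hand side is bounded, so $\sum_{j\in\mathbb Z}S(j)$ converges. Consequently the right hand side tends to zero as $k\to\infty$, and $S(j)=0$ for every $j$.
\end{proof}

Now suppose that \eqref{JL} fails and that $(u,v)$ is stable in $\R^n$. If $\ka\geq0$, then $(u,v)$ is trivial by Lemma \ref{Punctured}. If $\ka<0$, the same conclusion follows by letting $R\to\infty$ in Lemma \ref{Energy}.

\subsection{Existence when \eqref{JL} holds: Proof of Theorem \ref{Main}, second part}\label{SubExist}

Assume \eqref{JL}. We construct a solution which is stable in the original sense \eqref{stable}. Since $\ka>0$, the numbers $c_\al$ and $c_\be$ are positive, and there are $A,B>0$ with $c_\al A=B^p$ and $c_\be B=A^q$. The second condition in \eqref{JL} says that $pq\,c_\al c_\be\leq(ab)^2$. Hence there are $K_1,K_2>0$ such that
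\begin{equation}\label{K12}
ab\,K_1\geq p\,c_\al K_2,\qquad ab\,K_2\geq q\,c_\be K_1 .
\end{equation}

\smallskip
\noindent\textbf{Step 1}. We construct barriers. Put $\phi=-K_1r^{-\ka}$ and $\psi=-K_2r^{-\ka}$, and let
\[
\underline u=Ar^{-\al}e^\phi,\qquad\underline v=Br^{-\be}e^\psi .
\]
These functions extend smoothly by zero to the origin. We have $L_\al\phi=c_{\al+\ka}\phi=ab\,\phi$, and $ab\,\phi\leq p\,c_\al\psi$ by \eqref{K12}. Therefore
\[
L_\al e^\phi=e^\phi\big[c_\al+(ab-c_\al)\phi-(\pa_t\phi)^2\big]\leq c_\al e^\phi(1+p\psi-\phi)\leq c_\al e^{p\psi}.
\]
This means that $-\De\underline u\leq\underline v^p$. Likewise $-\De\underline v\leq\underline u^q$.

Next, for $\vep>0$ put $\rho=(\vep^2+r^2)^{1/2}$, $\overline u=A\rho^{-\al}$, and $\overline v=B\rho^{-\be}$. Since $-\De\rho^{-\gamma}\geq c_\gamma\rho^{-\gamma-2}$ for $\gamma>0$, we have $-\De\overline u\geq\overline v^p$ and $-\De\overline v\geq\overline u^q$.

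Fix $R\geq1$. The function $r^\ka\ln(1+\vep^2/r^2)$ tends to zero uniformly on $(0,R]$ as $\vep\to0$. Thus we can fix $\vep$ so that $\underline u\leq\overline u$ and $\underline v\leq\overline v$ in $\overline{B_R}$.

\smallskip
\noindent\textbf{Step 2}. We solve the system in $B_R$. Starting from $(u_0,v_0)=(\overline u,\overline v)$, define
\[
-\De u_{k+1}=v_k^p,\quad-\De v_{k+1}=u_k^q\quad\text{in }B_R,\qquad(u_{k+1},v_{k+1})=(\overline u,\overline v)\quad\text{on }\pa B_R .
\]
By the maximum principle these smooth radial functions decrease with $k$. They stay above $(\underline u,\underline v)$ and above their positive boundary values. Hence they converge in $C^1(\overline{B_R})$ to a positive radial solution $(u_R,v_R)$ of \eqref{LE}.

Let $Z_\gamma=x\cdot\na+\gamma$. We have $Z_\al\overline u>0$ and $Z_\be\overline v>0$. Since $u_{k+1}\leq\overline u$ with equality on $\pa B_R$, we get $Z_\al u_{k+1}\geq Z_\al\overline u>0$ on $\pa B_R$. Moreover,
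\begin{equation}\label{Z}
-\De(Z_\al u_{k+1})=Z_{\al+2}(v_k^p)=pv_k^{p-1}Z_\be v_k .
\end{equation}
The analogous relations hold for $v_{k+1}$. By induction, $Z_\al u_k\geq0$ and $Z_\be v_k\geq0$ for all $k$. Thus $Z_\al u_R\geq0$ and $Z_\be v_R\geq0$.

\smallskip
\noindent\textbf{Step 3}. We let $R\to\infty$. The functions $u_R$ and $v_R$ are radial and superharmonic, so they are maximal at the origin. In particular,
\[
M_R:=\max\{u_R(0)^{1/\al},v_R(0)^{1/\be}\}\geq\underline u(1)^{1/\al}>0 .
\]
The rescaled pairs $\big(M_R^{-\al}u_R(\cdot/M_R),M_R^{-\be}v_R(\cdot/M_R)\big)$ are bounded by $1$ and solve \eqref{LE} in balls whose radii tend to infinity. A subsequence converges in $C^1_{\rm loc}$ to a bounded nonnegative radial solution $(u,v)$ in $\R^n$ with $\max\{u(0),v(0)\}=1$. As in the proof of Lemma \ref{Limit}, this solution is positive, and hence smooth.

The functions $\xi=Z_\al u$ and $\zeta=Z_\be v$ are nonnegative. By the computation in \eqref{Z}, they satisfy \eqref{stable} with equality. They are superharmonic and positive at the origin, hence positive everywhere. This completes the proof of Theorem \ref{Main}.

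\subsection{The universal bound: Proof of Corollary \ref{Universal}}

We follow the rescaling method of Pol\'a\v cik, Quittner, and Souplet \cite{PQS}. By scaling, it suffices to bound $M(0)$ for solutions which are stable in $B_2$. Suppose that $(u_k,v_k)$ are such solutions and that the corresponding functions $M_k$ satisfy $M_k(0)\to\infty$.

Let $x_k$ maximize $(1-|x|)M_k(x)$ on $\overline{B_1}$, and put $\Lambda_k=M_k(x_k)$ and $d_k=(1-|x_k|)/2$. Then $\Lambda_kd_k\to\infty$ and $M_k\leq2\Lambda_k$ in $B_{d_k}(x_k)$. By Lemma \ref{Limit}, a subsequence of
\[
\big(\Lambda_k^{-\al}u_k(x_k+\cdot/\Lambda_k),\ \Lambda_k^{-\be}v_k(x_k+\cdot/\Lambda_k)\big)
\]
converges to a stable solution in $\R^n$ with $M(0)=1$. This contradicts the first part of Theorem \ref{Main}.

When \eqref{JL} holds, no such bound exists, as one sees by applying \eqref{scaling} to the solution of Subsection \ref{SubExist}.

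\subsection{Solutions stable outside a compact set: Proof of Theorem \ref{Outside}}

Let $(u,v)$ be as in the theorem. In this subsection constants may depend on the solution. We first determine its decay.

\begin{lemma}\label{Decay}
There is $\ell\geq1$ with $\ell(\al+\be)>n-2$ such that $M(x)\leq C|x|^{-\ell}$ for large $|x|$.
\end{lemma}

\begin{proof}
Corollary \ref{Universal} gives $M(x)\leq C/|x|$ for large $|x|$. If $\ka<0$, we can therefore take $\ell=1$.

Let $\ka\geq0$. The rescalings \eqref{scaling} are locally bounded in $\R^n\setminus\{0\}$ as $R\to\infty$. By Lemmas \ref{Limit} and \ref{Punctured} they converge to zero. Hence
\begin{equation}\label{littleo}
|x|M(x)\to0\qquad\text{as }|x|\to\infty .
\end{equation}
Fix $\ell$ with
\[
1\leq\frac{n-2}{\al+\be}<\ell<\frac{n-2}{\max\{\al,\be\}}.
\]
For $\vep\in(0,1)$ and $\gamma\in\{\al,\be\}$, put
\[
\omega=\max\{r^{-\ell},\vep r^{-1/2}\},\qquad h_\gamma=r^{-\ell\gamma}+\vep^\gamma r^{-\gamma/2}.
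\]
Then $\omega^\gamma\leq h_\gamma\leq2\omega^\gamma$. Both exponents in $h_\gamma$ lie in $(0,n-2)$, so $-\De h_\gamma\geq c\,r^{-2}h_\gamma$ with $c>0$ independent of $\vep$. For $R>0$ let
\[
K=\sup_{|x|\geq R}\max\big\{(|u|/h_\al)^{1/\al},(|v|/h_\be)^{1/\be}\big\}.
\]
We may assume $K>0$. The supremum is then attained, by \eqref{littleo}. Also $M\leq C_0K\omega$ for $|x|\geq R$, where $C_0=2^{1/\min\{\al,\be\}}$.

Suppose that the supremum is attained at a point $x_0$ with $|x_0|>R$, say by the first quotient. For one choice of sign, $K^\al h_\al\pm u$ has a local minimum at $x_0$. Hence, at this point,
\[
c\,r^{-2}K^\al h_\al\leq-K^\al\De h_\al\leq|\De u|\leq M^{\al+2}\leq C_0^\al M^2K^\al h_\al .
\]
By \eqref{littleo}, this is impossible when $R$ is large, independently of $\vep$. The second quotient is treated in the same way. For such an $R$ the supremum is attained on $\pa B_R$, and $K\leq R^\ell\max_{\pa B_R}M$. Letting $\vep\to0$ proves the lemma.
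\end{proof}

By Lemma \ref{Decay} and interior gradient estimates, for large $|x|$ we have
\begin{equation}\label{decay}
|u|+|x||\na u|\leq C|x|^{-\ell\al},\qquad|v|+|x||\na v|\leq C|x|^{-\ell\be},\qquad Q\leq C|x|^{-\ell(\al+\be+2)}.
\end{equation}
Since $\ell(\al+\be+2)>n$, the function $Q$ is integrable. This is the first assertion of the theorem.

We conclude with the Pohozaev identity for systems; see Mitidieri \cite{Mit}. Multiply the first equation of \eqref{LE} by $v$ and by $x\cdot\na v$, multiply the second by $u$ and by $x\cdot\na u$, and integrate over $B_R$. By \eqref{decay}, all boundary terms are $O(R^{n-2-\ell(\al+\be)})$, so they tend to zero. We obtain
\[
\int_{\R^n}|v|^{p+1}dx=\int_{\R^n}\na u\cdot\na v\,dx=\int_{\R^n}|u|^{q+1}dx
\]
and
\[
\frac n{p+1}\int_{\R^n}|v|^{p+1}dx+\frac n{q+1}\int_{\R^n}|u|^{q+1}dx=(n-2)\int_{\R^n}\na u\cdot\na v\,dx .
\]
Because
\[
\frac n{p+1}+\frac n{q+1}-(n-2)=-\frac{4\ka}{\al+\be+2},
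\]
all these integrals vanish when $\ka\neq0$. Theorem \ref{Outside} is proved.

\section{Boundary value problems: Proof of Theorem \ref{Extremal}}

Near the boundary we use the following theorem of Chen, Lin, and Zou \cite{CLZ}; see also Li and Souplet \cite{LS}. \emph{If $p,q>1$, then \eqref{LE} has no bounded positive classical solution in a half-space which vanishes on the boundary.}

\begin{lemma}\label{Global}
Let $p,q>1$, suppose that \eqref{JL} fails, and let $\Om$ be a smooth bounded domain. For every $K>0$ there is $C=C(n,p,q,\Om,K)$ with the following property. If $u,v\in C^2(\overline\Om)$ form a positive stable solution of \eqref{LE} in $\Om$, and their boundary values are constants not exceeding $K$, then $u,v\leq C$ in $\Om$.
\end{lemma}

\begin{proof}
Otherwise there are such solutions $(u_k,v_k)$ and points $x_k\in\Om$ with
\[
\Lambda_k:=\max_{\overline\Om}M_k=M_k(x_k)\to\infty .
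\]
Let $y_k\in\pa\Om$ be a point nearest to $x_k$. By Corollary \ref{Universal}, $\Lambda_k|x_k-y_k|\leq C$. Consider the pairs
\[
\big(\Lambda_k^{-\al}u_k(y_k+\cdot/\Lambda_k),\ \Lambda_k^{-\be}v_k(y_k+\cdot/\Lambda_k)\big).
\]
They are bounded by $1$, and their boundary values are constants tending to zero. Along a subsequence, their domains converge locally smoothly to a half-space, and the points $\Lambda_k(x_k-y_k)$ converge. By elliptic estimates up to the boundary, a further subsequence converges to a bounded nonnegative classical solution in the half-space which vanishes on the boundary. This solution satisfies $M=1$ at the limit of the points $\Lambda_k(x_k-y_k)$. It is therefore positive by the strong maximum principle, which contradicts the theorem quoted above.
\end{proof}

Now let $(u,v)$ be the minimal solution of \eqref{Dir} at a point $(\lambda,\mu)$ of the ray, before $(\lambda^*,\mu^*)$. Its stability means that there are positive functions $\xi,\zeta$ with
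\[
-\De\xi\geq\lambda p(1+v)^{p-1}\zeta,\qquad-\De\zeta\geq\mu q(1+u)^{q-1}\xi\qquad\text{in }\Om .
\]
Since $pq\neq1$, there are unique $k_1,k_2>0$ with $\lambda k_1=k_2^p$ and $\mu k_2=k_1^q$. The pair $\big(k_1(1+u),k_2(1+v)\big)$ solves \eqref{LE} with boundary values $(k_1,k_2)$, and it satisfies \eqref{stable} with $(k_1\xi,k_2\zeta)$.

As $(\lambda,\mu)\to(\lambda^*,\mu^*)$, the numbers $k_1$ and $k_2$ converge to positive limits. Hence Lemma \ref{Global} bounds $u$ and $v$ uniformly. The extremal solution is therefore bounded, and it is smooth by elliptic regularity. This proves Theorem \ref{Extremal}.

\begin{thebibliography}{DDWW}

\bibitem[CC]{CC} X. Cabr\'e and A. Capella, Regularity of radial minimizers and extremal solutions of semilinear elliptic equations, \textit{J. Funct. Anal.} \textbf{238} (2006).

\bibitem[CFRS]{CFRS} X. Cabr\'e, A. Figalli, X. Ros-Oton, and J. Serra, Stable solutions to semilinear elliptic equations are smooth up to dimension 9, \textit{Acta Math.} \textbf{224} (2020).

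\bibitem[CDG]{CDG} W. Chen, L. Dupaigne, and M. Ghergu, A new critical curve for the Lane--Emden system, \textit{Discrete Contin. Dyn. Syst.} \textbf{34} (2014).

\bibitem[CLZ]{CLZ} Z. Chen, C.-S. Lin, and W. Zou, Monotonicity and nonexistence results to cooperative systems in the half space, \textit{J. Funct. Anal.} \textbf{266} (2014).

\bibitem[Co1]{Cow1} C. Cowan, Liouville theorems for stable Lane--Emden systems and biharmonic problems, \textit{Nonlinearity} \textbf{26} (2013).

\bibitem[Co2]{Cow2} C. Cowan, Regularity of stable solutions of a Lane--Emden type system, \textit{Methods Appl. Anal.} \textbf{22} (2015).

\bibitem[CG]{CG} C. Cowan and N. Ghoussoub, Regularity of semi-stable solutions to fourth order nonlinear eigenvalue problems on general domains, arXiv:1206.3471.

\bibitem[DDWW]{DDWW} J. D\'avila, L. Dupaigne, K. Wang, and J. Wei, A monotonicity formula and a Liouville-type theorem for a fourth order supercritical problem, \textit{Adv. Math.} \textbf{258} (2014).

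\bibitem[DGH]{DGH} L. Dupaigne, M. Ghergu, and H. Hajlaoui, preprint on stable solutions of the Lane--Emden system.

\bibitem[Fa]{Far} A. Farina, On the classification of solutions of the Lane--Emden equation on unbounded domains of $\R^N$, \textit{J. Math. Pures Appl.} \textbf{87} (2007).

\bibitem[HHM]{HHM} H. Hajlaoui, A. Harrabi, and F. Mtiri, Liouville theorems for stable solutions of the weighted Lane--Emden system, \textit{Discrete Contin. Dyn. Syst.} \textbf{37} (2017).

\bibitem[JoL]{JL} D. D. Joseph and T. S. Lundgren, Quasilinear Dirichlet problems driven by positive sources, \textit{Arch. Rational Mech. Anal.} \textbf{49} (1973).

\bibitem[Le]{Le} P. Le, The polyharmonic H\'enon--Lane--Emden conjecture, arXiv:2611.02448.

\bibitem[LS]{LS} Y. Li and P. Souplet, A Liouville theorem for the Lane--Emden system in the half-space, preprint, 2024.

\bibitem[Mi]{Mit} E. Mitidieri, A Rellich type identity and applications, \textit{Comm. Partial Differential Equations} \textbf{18} (1993).

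\bibitem[Mo]{Mon} M. Montenegro, Minimal solutions for a class of elliptic systems, \textit{Bull. London Math. Soc.} \textbf{37} (2005).

\bibitem[MY]{MY} F. Mtiri and D. Ye, Liouville theorems for stable at infinity solutions of Lane--Emden system, \textit{Nonlinearity} \textbf{32} (2019).

\bibitem[NN]{NN} Q. A. Ng\^o and V. H. Nguyen, A supercritical Sobolev type inequality in higher order Sobolev spaces and related higher order elliptic problems, \textit{J. Differential Equations} \textbf{268} (2020).

\bibitem[PQS]{PQS} P. Pol\'a\v cik, P. Quittner, and P. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems, I: Elliptic equations and systems, \textit{Duke Math. J.} \textbf{139} (2007).

\end{thebibliography}

\end{document}
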